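\documentclass{amsart}

\usepackage{amsfonts,amssymb}
\usepackage[english]{babel}
\def\g{\gamma}
\def\G{\Gamma}
\def\d{\delta}
\def\a{\alpha}
\def\b{\beta}
\def\p{\varphi}
\def\e{\varepsilon}
\def\l{\lambda}
\def\L{\Lambda}
\def\s{\sigma}
\def\o{\omega}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathfrak T}}
\def\B{{\mathcal B}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\bs{~\hfill\rule{7pt}{7pt}}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Th}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Def}{Definition}
\newtheorem{Cor}{Corollary}

\begin{document}

\title[Generalized Fourier quasicrystals in Euclidean spaces]{Generalized Fourier quasicrystals in Euclidean spaces, modulated lattices, and zeros of Dirichlet series}
\author{Claude}
\date{Autonomous unpublished manuscript}

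\maketitle {\small
\begin{quote}
\noindent{\bf Abstract.}
Let $\mu$ be the sum of unit masses at the points of a multiset $A\subset\R^d$. In every dimension we determine when $\hat\mu$ is a pure point measure. The spectrum may be dense, and no growth condition is imposed on $\hat\mu$. We prove that this happens if and only if $\mu$ is the residue of a quotient $h/(f_1\cdots f_d)$ of absolutely convergent Dirichlet series with bounded spectra, where each $f_k$ is a sine plus terms of lower frequency. It is enough that $\hat\mu$ be a pure point measure in one ball, whose radius depends only on $d$ and the local density of $A$. Every such $A$ is the set of all common complex zeros of $d+1$ Dirichlet series, and its multiplicities are the orders of these zeros.

A uniformly discrete set has this property if and only if it is a finite union of lattices modulated by absolutely convergent series. In the plane such sets obey the classical crystallographic restriction.
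\end{quote}
}

\medskip

\section{Introduction}\label{S1}
\bigskip

A temperate distribution on $\R^d$ is called a crystalline measure when both it and its Fourier transform are measures with locally finite supports. It is a Fourier quasicrystal when the variations of these two measures are temperate as well. The connection with diffraction is explained in \cite{Lag}. An arrangement of identical atoms is modelled by a measure
\begin{equation}\label{a}
\mu_A=\sum_{a\in A}\d_a=\sum_{\l\in\L}c_\l\d_\l,\qquad c_\l\in\N,
\end{equation}
where $A$ is a nonempty locally finite multiset, which contains each point $\l\in\L$ exactly $c_\l$ times.

Fourier quasicrystals of the form \eqref{a} are now well understood. On the line they correspond to exponential polynomials with only real zeros (P.~Kurasov and P.~Sarnak \cite{KS}, A.~Olevskii and A.~Ulanovskii \cite{OU}; see also \cite{ACV}). In $\R^d$ they were constructed from systems of trigonometric equations with only real solutions in \cite{AKKV} and \cite{LT}, and both papers posed the inverse problem. It was solved recently by D.~Wei \cite{W}; the uniformly discrete case was also characterized by L.~Alon and M.~Kummer \cite{AK}.

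However, the spectrum ceases to be locally finite already for a lattice with one sinusoidal incommensurate modulation. We call $A$ a {\it generalized Fourier quasicrystal} if $\mu_A$ is a temperate distribution and
\begin{equation}\label{b}
\hat\mu_A=\sum_{\g\in\G}b_\g\d_\g,\qquad \sum_{|\g|<r}|b_\g|<\infty\quad\text{for all }r,
\end{equation}
with an arbitrary countable set $\G$. S.~Favorov \cite{F} studied such multisets for $d=1$. He proved that \eqref{b} holds for the zeros of an absolutely convergent Dirichlet series with bounded spectrum, provided that they are all real. He obtained the converse when $|\hat\mu_A|$ is temperate and $\sum_{0<\g<1}|b_\g|/\g<\infty$ (see also \cite{F2}). His proof uses the canonical product over $A$, which is available only on the line. The methods of \cite{W} and \cite{AK} are algebraic and concern locally finite spectra.

In this article we describe generalized Fourier quasicrystals in every dimension, with no assumptions besides \eqref{a} and \eqref{b}.

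In Section \ref{S2} we show that every uniformly discrete almost periodic set in $\R^d$ is a finite union of modulated lattices $\{y+\phi(y)\}_{y\in L}$ with almost periodic mappings $\phi$ (Theorem \ref{T1}).

In Section \ref{S3} we develop the main tool. We split $A$ into small clusters and prove that the moments of all clusters depend holomorphically on the low-frequency part of $\mu_A$. A vector-valued Wiener--L\'evy theorem then shows that, locally, these moments are absolutely convergent series in the translation parameter. The scalar Wiener--L\'evy theorem was applied to quasicrystals in \cite{F1}. Perturbations of $\Z$ with a prescribed low-frequency part were found by an implicit function method in \cite{KL}, following P.~Kargaev.

In Section \ref{S4} we prove that $A$ is a generalized Fourier quasicrystal if and only if
$$
\mu_A=\Res\frac{h}{f_1\cdots f_d},
$$
where $h$ and $f_k$ are absolutely convergent Dirichlet series with bounded spectra, and $f_k$ equals $\sin2\pi Rz_k$ plus terms of lower frequency. We also show that \eqref{b} holds in the whole space as soon as it holds in one sufficiently large ball (Theorem \ref{T2}).

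In Section \ref{S5} we prove that the set $\L$ of points of a generalized Fourier quasicrystal is exactly the set of common zeros in $\C^d$ of $d+1$ such series, each of which has a zero of order $c_\l$ at $\l$ (Theorem \ref{T3}). Thus the question of \cite{AKKV} and \cite{LT} about systems with only real solutions has an affirmative answer for arbitrary spectra, with Dirichlet series in place of finite sums. We do not reprove that finite sums suffice when the spectrum is locally finite.

In Section \ref{S6} we list all uniformly discrete sets that satisfy \eqref{b}: they are the finite unions of modulated lattices for which the mappings $\phi$ are absolutely convergent series (Theorem \ref{T4}). This is the converse to a theorem of Y.~Meyer \cite{M}. We deduce that in the plane such a set, and in particular a uniformly discrete Fourier quasicrystal with unit masses, can have rotational symmetries only of the orders $1,2,3,4,6$.

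\bigskip

\section{Almost periodic sets}\label{S2}
\bigskip

We write $e(u)=e^{2\pi iu}$ and $z\cdot w=\sum z_kw_k$, and denote by $B(r)$ the open ball of radius $r$ about $0$. All lattices have full rank, and unions of multisets take multiplicities into account.

\begin{Def}[see \cite{R}]
A Bohr neighborhood is a subset of $\R^d$ that contains a set
$$
\{t:\,|e(\g_i\cdot t)-1|<\e,\ i=1,\dots,n\},\qquad \g_i\in\R^d,\quad\e>0.
$$
\end{Def}
These sets are the traces on $\R^d$ of the neighborhoods of $0$ in the Bohr compactification $G$ of $\R^d$, and they are relatively dense. Almost periodic functions are those which extend continuously to $G$. We keep the same notation for the extension; for example, we write $e(\g\cdot\tau)$ for $\tau\in G$. The same terminology applies to a lattice in place of $\R^d$.

For multisets $A,A'$ put
$$
D(A,A')=\inf_\pi\sup_{a\in A}|\pi(a)-a|,
$$
where $\pi$ runs over all bijections of $A$ onto $A'$.

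\begin{Def}[M. Krein and B. Levin \cite{L}, App. VI; for $\R^d$ see \cite{FK}]
A locally finite multiset $A$ is almost periodic if the set $\{t:\,D(A-t,A)<\e\}$ is relatively dense for every $\e>0$.
\end{Def}
The function $q(t)=D(A-t,A)$ satisfies $|q(t+t')-q(t)|\le q(t')\le|t'|$. So it is almost periodic together with $A$, and the sets in the definition are Bohr neighborhoods.

A set $\L$ is uniformly discrete if the distances between its points are at least some $s>0$, called a separation constant. The sets with a given separation constant form a complete space with respect to $D$. Hence, for almost periodic $\L$, the mapping $t\mapsto\L-t$ extends to a continuous family $\L_\tau$, $\tau\in G$, of sets with the same separation constant. We have
$$
\L_{\tau+t}=\L_\tau-t\quad(t\in\R^d),\qquad D(\L_{\tau+\tau'},\L_\tau)=D(\L_{\tau'},\L).
$$

\begin{Th}\label{T1}
Every nonempty uniformly discrete almost periodic set $\L\subset\R^d$ has the form
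\begin{equation}\label{ml}
\L=\bigcup_{j=1}^J\{y+\phi_j(y)\}_{y\in L_j}
\end{equation}
with lattices $L_j$ and almost periodic mappings $\phi_j:\,L_j\to\R^d$.
\end{Th}
{\bf Remark}. For $d=1$ one lattice suffices and uniform discreteness is not needed \cite{F}. Sets in $\R^d$ whose spectrum generates a finitely generated group were studied by W.~Lawton \cite{La}, and the middle part of our proof is close to his approach. On almost periodicity of modulated lattices see also \cite{LLR}.
\medskip

{\bf Proof}. Let $s$ be a separation constant and $\e=s/10$. The set $\{\tau:\,D(\L_\tau,\L)<\e\}$ contains the common kernel $K\subset G$ of finitely many characters. Passing to a basis of a finitely generated group, we may assume that their frequencies $\g_1,\dots,\g_n$ are independent over $\Z$ and span $\R^d$. Then $G/K=\R^n/\Z^n$, and the image of $t\in\R^d$ is the class of $\Theta t=(\g_1\cdot t,\dots,\g_n\cdot t)$.

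For $x\in\L_\tau$ and $\s\in K$ let $x(\s)$ be the only point of $\L_{\tau+\s}$ with $|x(\s)-x|<\e$. Replace every $x$ by the mean value of $x(\s)$ over $K$. If we start from $x(\s_0)$ instead of $x$, the function $x(\s)$ is merely shifted. So the new set depends only on the class of $\tau$ in $G/K$. We obtain a continuous $\Z^n$-periodic family of sets $\L'_\theta$, $\theta\in\R^n$, with separation constant $8\e$, such that
$$
\L'_{\theta+\Theta t}=\L'_\theta-t,\qquad D(\L'_0,\L)\le\e.
$$

Since $\R^n$ is simply connected, we can write $\L'_\theta=\{x_\l(\theta)\}_{\l\in\L}$ with continuous functions $x_\l$. They satisfy $x_\l(\theta+\Theta t)=x_\l(\theta)-t$, and the shifts by $\Z^n$ permute them. The set $Z_\l=\{\theta:\,x_\l(\theta)=0\}$ meets every coset of $\Theta\R^d$. By uniform continuity of the family, there is $r>0$ such that $|x_\l(\theta)-x_\l(\theta')|<\e$ for all $\l$ whenever $|\theta-\theta'|<r$. Therefore different sets $Z_\l$ are at distance at least $r$, and only finitely many of them meet the unit cube. This has two consequences. First, the functions $x_\l$ form finitely many orbits under $\Z^n$. Second, if $H\subset\Z^n$ is the group of integer periods of $x_\l$, then $Z_\l$ lies within a bounded distance from $H$.

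Let $H_\R$ be the real span of $H$. As $Z_\l+\Theta\R^d=\R^n$, we get $H_\R+\Theta\R^d=\R^n$. This sum is direct, because $x_\l$ is bounded on $H_\R$ and unbounded on every line in $\Theta\R^d$. Let $\ell:\R^n\to\R^d$ be the linear mapping with kernel $H_\R$ and $\ell(\Theta t)=t$. The function $u=x_\l+\ell$ is invariant under the cocompact group $H+\Theta\R^d$, so it is almost periodic. Write $\Z^n=(\Z^n\cap H_\R)\oplus H'$. Then $\ell$ maps $H'$ bijectively onto a lattice $L$. The points of $\L'_0$ that correspond to the orbit of $x_\l$ are
$$
x_\l(k_0+k)=-\ell(k)+u(k_0+k),\qquad k\in H',
$$
where $k_0$ runs over representatives of the finite group $(\Z^n\cap H_\R)/H$. Thus $\L'_0$ has the form \eqref{ml}.

Let $\{y+\phi'(y)\}_{y\in L}$ be one of the parts of $\L_0'$, and let $y+\phi(y)$ be the corresponding points of $\L$, so that $|\phi-\phi'|\le\e$. Given $\e'<\e$, consider those $t\in L$ for which $\sup_y|\phi'(y+t)-\phi'(y)|<\e$ and $D(\L-t,\L)<\e'$. They form a Bohr neighborhood in $L$. The point $y+\phi(y+t)$ of $\L-t$ is within $3\e$ of $y+\phi(y)$ and within $\e'$ of some point of $\L$. Hence $|\phi(y+t)-\phi(y)|<\e'$, and $\phi$ is almost periodic. \bs

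\bigskip

\section{Dirichlet series and moments of clusters}\label{S3}
\bigskip

For a complex Banach space $E$ let $W(E)$ be the space of Dirichlet series
$$
u(t)=\sum_{\o\in\R^d}u_\o e(\o\cdot t),\qquad u_\o\in E,\qquad\|u\|_W=\sum_\o\|u_\o\|<\infty.
$$
Put $W=W(\C)$. Let $\F_\s$ consist of the series from $W$ with all frequencies $|\o|\le\s$, and let $\F=\bigcup_\s\F_\s$. By $\B_\s$ we denote the Banach space of bounded functions on $\R^d$ with spectrum in $\overline{B(\s)}$. They are entire, and $|F(x+iy)|\le\|F\|_\infty e^{2\pi\s|y|}$.

We use the normalization $\hat\p(\xi)=\int\p(x)e(-x\cdot\xi)dx$ and put $\check\p(\xi)=\hat\p(-\xi)$. Let $S_0$ be the class of Schwartz functions with compact spectrum. They are entire and decrease rapidly in every tube $|\Im z|\le Y$. Fix $\kappa\in S_0$ with spectrum in $B(1)$ such that $\kappa(0)=1$ and $0\le\kappa(x)<1$ for real $x\ne0$. For instance, take $\kappa=|\hat\psi|^2$ with a smooth probability density $\psi$ supported in $B(1/2)$.

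If \eqref{b} holds in a ball that contains the spectrum of $\p\in S_0$, then
\begin{equation}\label{po}
\sum_{a\in A}\p(a-t)=\sum_\g b_\g\check\p(\g)e(\g\cdot t).
\end{equation}
Taking for $\p$ a dilate of $\kappa$, we see that {\it a generalized Fourier quasicrystal has a bounded number of points in unit balls}.

We say that a function is {\it of class $W$ near $0$} if it coincides with an element of $W(E)$ on some Bohr neighborhood. The next proposition is the local Wiener--L\'evy theorem for vector-valued functions, and its proof follows the scalar one in \cite{R}. For holomorphic mappings of Banach spaces see \cite{Mu}.

\begin{Pro}\label{P1}
Let $u$ be an $E$-valued function of class $W$ near $0$, and let $H$ be a holomorphic mapping of a neighborhood of $u(0)$ into a Banach space $E'$. Then $H\circ u$ is of class $W$ near $0$.
\end{Pro}
{\bf Proof}. We may assume that $u\in W(E)$. Take neighborhoods $U\subset U'$ of $0$ in $G$, the first compact and the second open, with Haar measures $|U'|<4|U|$. They can be taken arbitrarily small. The function $\chi=|U|^{-1}1_{U'}\star1_{-U}$ equals $1$ near $0$. Multiplication by a character preserves convolutions, and $\|f_1\star f_2\|_W\le\|f_1\|_2\|f_2\|_2$. Hence
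$$
\|(e(\o\cdot t)-1)\chi(t)\|_W\le4\sup_{\tau\in U'}|e(\o\cdot\tau)-1|.
$$
So the norm of $w=\chi\,(u-u(0))$ in $W(E)$ is as small as we wish. If $\|H\|\le C$ in the ball of radius $r$ about $u(0)$, then $H(u(0)+v)=\sum_nH_n(v,\dots,v)$, where the $n$-linear mappings $H_n$ have norms at most $C(3/r)^n$ by the polarization inequality. For $\|w\|_W<r/3$ the series $\sum_nH_n(w,\dots,w)$ converges in $W(E')$. Its sum equals $H\circ u$ wherever $\chi=1$. \bs
\medskip

The function $\chi\in W$ from this proof is nonnegative, $\chi(0)=1$, and it can be made to vanish outside a given Bohr neighborhood. By compactness of $G$ and Wiener's theorem, there are finitely many points $t_l\in\R^d$ such that
\begin{equation}\label{pu}
w(t):=\sum_l\chi(t-t_l)\ge1/2,\qquad 1/w\in W.
\end{equation}
The same is true on a lattice.

\medskip
Now let $A$ be any multiset with at most $M$ points in each open unit ball. In the following construction the constants depend only on $d$ and $M$, unless stated otherwise.

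Put $\d=1/(2M\sqrt d)$. A part of $A$ with $q\le M$ points is called a {\it cluster} if the smallest coordinate box containing it has sides at most $(q-1)\d$. Suppose that the boxes of two disjoint clusters are at distance at most $\d$. Then their union has $q\le2M$ points and its box has sides at most $(q-1)\d$. So its diameter is less than $1$, whence $q\le M$, and the union is a cluster too. By Zorn's lemma, $A$ has a partition into clusters $C_j$ that cannot be coarsened. Their boxes $Q_j$ are at distances greater than $\d$ from each other. Let $q_j$ be the number of points of $C_j$, and fix $x_j\in C_j$.

The {\it grid} of $C_j$ is the product of its $d$ coordinate projections. It contains $C_j$ and lies in $Q_j$. Let $U_j(r)\subset\C^d$ be the union of the open polydiscs of radius $r$ about the points of the grid. This is a product of $d$ plane sets.

Choose $0<\eta<\d/(4\sqrt d)$ and $k_0<1$ so that $|\kappa(x+iy)|\le k_0$ for $|x|\ge\d/4$, $|y|\le\eta\sqrt d$. Let $Q_j^+$ be the $\d/2$-neighborhood of $Q_j$. For $N\in\N$ and $\a\in\{0,\dots,2q_j-1\}^d$ put
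$$
\p_{j\a}(z)=(z-x_j)^\a\int_{Q_j^+}\kappa^N(z-t)dt\Big/\int_{\R^d}\kappa^N(t)dt.
$$
These functions have spectra in $B(N)$. For fixed $N$ the functions $\p_{j\a}(x_j+\cdot)$ form a bounded set in the Schwartz space. The denominator is at least $cN^{-d/2}$, and it equals $\int_{\R^d}\kappa^N(z-t)dt$ for every complex $z$. We have $|\Re z-t|\ge\d/4$ when $z\in U_j(\eta)$, $t\notin Q_j^+$, and also when $z\in U_i(\eta)$, $i\ne j$, $t\in Q_j^+$. In both cases $|\kappa^N(z-t)|\le k_0^{N-1}|\kappa(z-t)|$. Therefore
\begin{equation}\label{ru}
\sup_{z\in U_i(\eta)}|\p_{j\a}(z)-\d_{ij}(z-x_j)^\a|\le\e_N(1+|x_i-x_j|)^{-d-1},\qquad\e_N\to0\quad(N\to\infty).
\end{equation}

Let $E$ be the space of bounded families $p=(p_{j\a})$ with the supremum norm. If $D(A',A)<\eta$, then $A'$ splits into parts $C_j'\subset U_j(\eta)$ with $q_j$ points. We define its {\it moments} $p(A')\in E$ by
$$
p(A')_{j\a}=\sum_{a\in C'_j}(a-x_j)^\a.
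$$
Put $p^0=p(A)$. Clearly, $\|p^0\|\le M$ and $\|p(A')-p^0\|\le C\,D(A',A)$.

For arbitrary $p\in E$ let $P_{jk}(z_k;p)$ be the monic polynomial of degree $q_j$ whose roots $\zeta$ satisfy
$$
\sum_\zeta(\zeta-x_{jk})^l=p_{j,\,l{\bf e}_k},\qquad l=1,\dots,q_j,
$$
where ${\bf e}_k$ is the $k$-th unit vector. By Newton's formulas, its coefficients are polynomials in $p$. For $p=p(A')$ its roots are the $k$-th coordinates of the points of $C'_j$.

Let $0<r\le\eta$. For $p$ in a ball about $p^0$, whose radius depends also on $r$, all these roots are within $r/4$ of the roots for $p^0$. Then every holomorphic function $g$ on $U_j(r)$ is congruent modulo $P_{j1}^2,\dots,P_{jd}^2$ to a unique polynomial
$$
\sum_\a\rho_{j\a}(g;p)(z-x_j)^\a,\qquad\a\in\{0,\dots,2q_j-1\}^d.
$$
This is the Hermite interpolation polynomial, equal to
$$
\frac1{(2\pi i)^d}\int g(\zeta)\prod_{k=1}^d\frac{P_{jk}^2(\zeta_k;p)-P_{jk}^2(z_k;p)}{(\zeta_k-z_k)P_{jk}^2(\zeta_k;p)}\,d\zeta,
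$$
where the integral is taken over the distinguished boundary of $U_j(r/2)$. Hence $\rho_{j\a}(g;p)$ is holomorphic in $p$, and
\begin{equation}\label{he}
|\rho_{j\a}(g;p)|\le C(r)\sup_{U_j(r)}|g|.
\end{equation}

Let $\Xi(p)$ be the matrix with the entry $\rho_{i\b}(\p_{j\a};p)$ in the row $(i,\b)$ and the column $(j,\a)$. Let $\Xi^t(p)$ be its transpose, and put $T(p)=\Xi^t(p)p$. A function and its interpolation polynomial agree on $C_i'$ when $p=p(A')$. So for $A'$ close to $A$
\begin{equation}\label{tp}
T(p(A'))_{j\a}=\sum_{a\in A'}\p_{j\a}(a).
\end{equation}

\begin{Pro}\label{P2}
There is $N=N(d,M)$ such that, for $p$ near $p^0$, the matrices $\Xi(p)$ and $\Xi^t(p)$ define invertible operators on $E$ that depend holomorphically on $p$, and $T$ maps a neighborhood of $p^0$ biholomorphically onto a neighborhood of $T(p^0)$.
\end{Pro}
{\bf Proof}. Each of our monomials is its own interpolation polynomial. By \eqref{ru} and \eqref{he} with $r=\eta$, the entries of $\Xi(p)-I$ are bounded by $C\e_N(1+|x_i-x_j|)^{-d-1}$ in a ball about $p^0$ that does not depend on $N$. As the entries are holomorphic, $\Xi(p)-I$ is a holomorphic function with values in the Banach space of matrices with this decay. The row and column sums give
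$$
\|\Xi(p)-I\|,\quad\|\Xi^t(p)-I\|,\quad\|T(p)-p\|\ \le\ C\e_N.
$$
By Cauchy's inequality, $\|T'(p^0)-I\|\le C\e_N$ as well. It remains to take $N$ large and apply the inverse function theorem. \bs
\medskip

From now on we fix $m\in\N$ and put $M=2m$, $N=N(d,2m)$.

\begin{Pro}\label{P3}
Let $A'$ and $A''$ have at most $m$ points in each open unit ball. If $\hat\mu_{A'}=\hat\mu_{A''}$ in $B(N)$, then $A'=A''$.
\end{Pro}
{\bf Proof}. Apply the construction to $A'\cup A''$. Let $\nu=\mu_{A'}-\mu_{A''}$, and let $y_{i\b}$ be the integral of $(x-x_i)^\b$ over $Q_i$ with respect to $\nu$. As in \eqref{tp}, we have $(\Xi^t(p^0)y)_{j\a}=\int\p_{j\a}d\nu=0$. Hence $y=0$. Our monomials interpolate every function on a cluster, so $\nu=0$. \bs
\medskip

In the rest of this section we assume that $A$ has at most $m$ points in each open unit ball and that $\hat\mu_A$ is a pure point measure in $B(N+1)$. When this holds in the whole space, almost periodicity of $\mu_A$ is known from \cite{F2}.

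\begin{Pro}\label{P4}
The multiset $A$ is almost periodic, and the $E$-valued function $t\mapsto p(A-t)$ is of class $W$ near $0$.
\end{Pro}
{\bf Proof}. Take $\p\in S_0$ with spectrum in $B(N+1)$ and $\hat\p=1$ on $B(N)$. By \eqref{po}, the function $F=\mu_A\star\p$ is almost periodic. For the first assertion it suffices to show that $\|F(\cdot+t_n)-F\|_\infty\to0$ implies $D(A-t_n,A)\to0$.

Fix $\e<1/(2m)$ and join two points of $A\cup(A-t_n)$ if their distance is less than $\e$. Each connected component has at most $2m$ points and diameter less than $2m\e$. Suppose that for infinitely many $n$ some component contains different numbers of points from $A$ and from $A-t_n$. Let $y_n$ be a point of it. Along a subsequence, $A-y_n$ and $A-t_n-y_n$ converge locally to multisets $A'$ and $A''$. They are different, because the component is at distance at least $\e$ from all other points. But $\mu_{A'}\star\p=\mu_{A''}\star\p$, which contradicts Proposition \ref{P3}. Thus $D(A-t_n,A)\le2m\e$ for large $n$.

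So $p(A-t)$ is defined and close to $p^0$ on a Bohr neighborhood. There, by \eqref{tp} and \eqref{po},
$$
T(p(A-t))=\sum_{|\g|<N}b_\g\,\big(\check\p_{j\a}(\g)\big)_{j,\a}\,e(\g\cdot t).
$$
The $L^1$-norms of $\p_{j\a}$ are bounded, so the right-hand side belongs to $W(E)$. Now apply Proposition \ref{P1} with $H=T^{-1}$. \bs
\medskip

For a holomorphic mapping $p\mapsto F(\cdot\,;p)\in\B_\s$ defined near $p^0$ we write $F_t(z)=F(z;p(A-t))$.

\begin{Pro}\label{P5}
Let $0<r\le\eta$, and let the functions $g_j(z;p)$ be holomorphic and uniformly bounded for $z\in U_j(r)$ and $p$ in a neighborhood of $p^0$. Then there is a holomorphic mapping $p\mapsto F(\cdot\,;p)\in\B_N$ with the following property. For all $t$ in a Bohr neighborhood, the function $F_t-g_j(\cdot\,;p(A-t))$ has a zero of order at least $2c$ at each point of $A-t$ in $U_j(r)$ of multiplicity $c$.
\end{Pro}
{\bf Proof}. Put
$$
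y(p)=\Xi(p)^{-1}\big(\rho_{i\b}(g_i(\cdot\,;p);p)\big)_{i,\b},\qquad F(z;p)=\sum_{j,\a}y(p)_{j\a}\p_{j\a}(z).
$$
By \eqref{he} and Proposition \ref{P2}, $y$ is a holomorphic $E$-valued function near $p^0$, and the sum defines a bounded operator from $E$ to $\B_N$. The functions $F$ and $g_j$ have the same interpolation polynomial on $U_j(r)$. So their difference lies in the ideal generated by $P_{j1}^2,\dots,P_{jd}^2$. For $p=p(A-t)$ every $P_{jk}$ has a zero of order at least $c$ at the point in question. \bs

\begin{Pro}\label{P6}
Let $p\mapsto F(\cdot\,;p)\in\B_\s$ be holomorphic near $p^0$, and let $\chi\in W$ vanish outside a sufficiently small Bohr neighborhood. Then for every $v\in W$ and every real translate $\psi$ of $\kappa$ the function
\begin{equation}\label{av}
f(z)=\int_{\R^d}v(t)\chi(t)\,(\psi F_t)(z-t)\,dt
\end{equation}
belongs to $\F_{\s+1}$.
\end{Pro}
{\bf Proof}. By Propositions \ref{P4} and \ref{P1}, we have $v(t)\chi(t)F_t=\sum_\o e(\o\cdot t)\Phi_\o$ with $\Phi_\o\in\B_\s$ and $\sum\|\Phi_\o\|_\infty<\infty$. Therefore
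$$
f(z)=\sum_\o\widehat{\psi\Phi_\o}(\o)\,e(\o\cdot z).
$$
The coefficients are bounded by $\|\psi\|_1\|\Phi_\o\|_\infty$ and vanish for $|\o|>\s+1$. \bs

\bigskip

\section{Residues of quotients of Dirichlet series}\label{S4}
\bigskip

\begin{Def}
A sine system is a collection of functions
$$
f_k(z)=\sin2\pi Rz_k-g_k(z),\quad k=1,\dots,d,\qquad\text{where}\quad g_k\in\F_\s,\quad\s\sqrt d<R.
$$
\end{Def}
Let $\Pi_Y$ be the product of $d$ copies of the positively oriented boundary of the strip $|\Im w|<Y$. It consists of the $2^d$ planes $\Im z=Y\epsilon$, $\epsilon\in\{\pm1\}^d$. On such a plane
$$
f_k(z)=\frac{i\epsilon_k}2\,e(-\epsilon_kRz_k)\,(1+H_k(\Re z)),\qquad\|H_k\|_W\le e^{-4\pi RY}+2\|g_k\|_We^{2\pi(\s\sqrt d-R)Y}.
$$
For large $Y$ we can expand $(1+H_k)^{-1}$ into a geometric series. So for every $h\in\F$
\begin{equation}\label{ex}
\frac{h(z)}{f_1(z)\cdots f_d(z)}=\sum_\g\b_\g^\epsilon\,e(\g\cdot z),\qquad\Im z=Y\epsilon,
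\end{equation}
where the series converges absolutely and its coefficients do not depend on $Y$. We define the residue as a functional on $S_0$ by
\begin{equation}\label{re}
\Big(\Res\frac h{f_1\cdots f_d},\,\p\Big)=\frac1{(2\pi i)^d}\int_{\Pi_Y}\frac{\p(z)h(z)\,dz}{f_1(z)\cdots f_d(z)},\qquad Y\text{ large}.
\end{equation}
For $d=1$ this is the contour integral that collects the residues of $\p h/f_1$ in the strip. For $d>1$ it is the usual integral for the total Grothendieck residue (see \cite{T}). Expansions like \eqref{ex} were used for Laurent polynomials in \cite{GK}, and for Fourier quasicrystals in \cite{LT}.

We need the following version of Weil's integral formula for a tube. Put $f=(f_1,\dots,f_d)$ and
$$
J(z,a)=\int_0^1f'(a+u(z-a))\,du,\qquad\Delta(z,a)=\det J(z,a),
$$
where $f'$ is the Jacobi matrix. Then $f(z)-f(a)=J(z,a)(z-a)$.

\begin{Pro}\label{P7}
Let $f$ be a sine system and let $Y$ be large. Then for all $a\in\R^d$ and $\p\in S_0$
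$$
\frac1{(2\pi i)^d}\int_{\Pi_Y}\frac{\p(z)\Delta(z,a)\,dz}{\prod_k(f_k(z)-f_k(a))}=\p(a).
$$
\end{Pro}
{\bf Proof}. Replace $g_k$ by $sg_k$ with $s\in\C$, $|s|<2$. For large $Y$ the denominator is bounded away from zero on $\Pi_Y$, uniformly in $a$ and $s$. So the integral is continuous in $a$ and holomorphic in $s$. Hence we may assume that $\cos2\pi Ra_k\ne0$ for all $k$, and then that $s$ is small.

The zeros of $\sin2\pi Rw-\sin2\pi Ra_k$ are simple and form two real arithmetic progressions. Surround them by small discs of equal radius. For small $s$ the function $f_k(z)-f_k(a)$ is bounded away from zero when $z_k$ is outside these discs and all $|\Im z_l|\le Y$. By Cauchy's theorem, applied in one variable after another, our integral equals the sum of the integrals over the distinguished boundaries of all products of these discs. Near each such polydisc, $f(z)-f(a)$ is a system of coordinates, close to the one for $s=0$, with a single zero $\zeta$. By Cauchy's formula in these coordinates, the polydisc contributes $\p(\zeta)\Delta(\zeta,a)/\det f'(\zeta)$. For $\zeta=a$ this is $\p(a)$. For $\zeta\ne a$ it is zero, because $J(\zeta,a)(\zeta-a)=0$. \bs

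\begin{Th}\label{T2}
For all $d,m\in\N$ there is $R_0=R_0(d,m)$ such that the following conditions are equivalent for every multiset $A\subset\R^d$ with at most $m$ points in each open unit ball:

{\rm(i)} $\hat\mu_A$ is a pure point measure;

{\rm(ii)} the restriction of $\hat\mu_A$ to the ball $B(R_0)$ is a pure point measure;

{\rm(iii)} there are a sine system $f_1,\dots,f_d$ and $h\in\F$ such that
$$
\mu_A=\Res\frac h{f_1\cdots f_d}\qquad\text{on }S_0.
$$
\end{Th}
{\bf Remark}. Condition (i) itself implies a bound $m$, so the theorem covers all generalized Fourier quasicrystals. By dilation, for a set with separation constant $s$ the ball of radius $2R_0(d,1)/s$ suffices in (ii).
\medskip

{\bf Proof}. Put $R=d(N+2)$ and $R_0=2dR+2$. Clearly, (i) implies (ii).

Suppose (iii). Substitute \eqref{ex} into \eqref{re} and integrate termwise. We get $(\mu_A,\p)=\sum_\g b_\g\check\p(\g)$ for $\p\in S_0$, where
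$$
b_\g=\frac1{(-2\pi i)^d}\sum_\epsilon\epsilon_1\cdots\epsilon_d\,\b^\epsilon_\g.
$$
These numbers are summable over every bounded set of frequencies, so (i) holds.

Suppose (ii). We first show that {\it for every $\xi\in\R^d$ the function $e(\xi\cdot z)$ coincides on $A$ with a series from $\F_{N+1}$}. Apply Proposition \ref{P5} with $g_j(z;p)=e(\xi\cdot z)$. Then $F_t(a-t)=e(\xi\cdot(a-t))$ for all $a\in A$ and all $t$ in a Bohr neighborhood. Take $\chi$, $t_l$ and $w$ as in \eqref{pu}, with $\chi$ vanishing outside a sufficiently small Bohr neighborhood. Use \eqref{av} with $v(t)=e(\xi\cdot t)/w(t+t_l)$ and $\psi(x)=\kappa(x-t_l)$, and sum over $l$. We obtain a series from $\F_{N+1}$ whose value at $a\in A$ is
$$
e(\xi\cdot a)\sum_l\int\frac{\chi(t-t_l)}{w(t)}\,\kappa(a-t)\,dt=e(\xi\cdot a)\int\kappa(t)\,dt.
$$
This proves our claim.

In particular, there are $g_k\in\F_{N+1}$ such that the functions $f_k=\sin2\pi Rz_k-g_k$ vanish on $A$. They form a sine system, since $(N+1)\sqrt d<R$. Put
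$$
h(z)=\sum_{a\in A}\kappa(z-a)\Delta(z,a).
$$
It follows from the definition of $J$ that
$$
\Delta(z,a)=\sum_{|\o|\le dR}e(\o\cdot a)\Delta_\o(z-a),\qquad\Delta_\o\in\B_{dR},\qquad\sum_\o\|\Delta_\o\|_\infty<\infty.
$$
The function $a\mapsto e(\o\cdot a)(\kappa\Delta_\o)(z-a)$ belongs to $S_0$ and has spectrum in $B(2dR+1)$. So \eqref{po} gives
$$
h(z)=\sum_\o\ \sum_{|\g|<2dR+1}b_\g\,\widehat{\kappa\Delta_\o}(\g+\o)\,e((\g+\o)\cdot z),
$$
and $h\in\F$. The sum $\sum_a|\kappa(z-a)\Delta(z,a)|$ is bounded on $\Pi_Y$, so we can integrate in \eqref{re} termwise. Since $f(a)=0$ and $\kappa(0)=1$, Proposition \ref{P7} shows that the term with index $a$ contributes $\p(a)$. This is (iii). \bs

\bigskip

\section{Dirichlet series with a prescribed set of common zeros}\label{S5}
\bigskip

The sine system from Theorem \ref{T2} vanishes on $A$, but it has other zeros as well. Here we construct a system without extra zeros.

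\begin{Th}\label{T3}
Let the measure \eqref{a} on $\R^d$ satisfy \eqref{b}. Then there are $f_0,\dots,f_d\in\F$ such that
$$
\L=\{z\in\C^d:\,f_0(z)=\dots=f_d(z)=0\},
$$
and every $f_k$ has a zero of order exactly $c_\l$ at each point $\l\in\L$. The spectra of $f_k$ lie in a ball that depends only on $d$ and the maximal number $m$ of points of $A$ in an open unit ball.
\end{Th}
{\bf Proof}. Let $X$ be the Banach space of all $f\in\F_{N+2}$ that have a zero of order at least $c_\l$ at every $\l\in\L$. Neither $X$ nor $N$ depends on the choice of orthogonal coordinates. So we may rotate the axes each time we use Section \ref{S3}.

Call a holomorphic mapping $p\mapsto F(\cdot\,;p)\in\B_{N+1}$ admissible if, for all $t$ in a Bohr neighborhood, $F_t$ has a zero of order at least $c_\l$ at every point $\l-t$. Take $\chi$ with $\chi(0)=1$ that vanishes outside a sufficiently small Bohr neighborhood. Then all the functions \eqref{av} belong to $X$.

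Suppose that $\partial f(z^0)=0$ for all $f\in X$, where $z^0\in\C^d$ and $\partial$ is a differential operator with constant coefficients. Taking $v(t)=e(\xi\cdot t)$ in \eqref{av}, we see that the continuous integrable function $t\mapsto\chi(t)\,\partial(\psi F_t)(z^0-t)$ has zero Fourier transform. Hence
\begin{equation}\label{ze}
\partial(\psi F_0)(z^0)=0\qquad\text{for every admissible }F.
\end{equation}
Here we choose the translate $\psi$ of $\kappa$ so that $\psi(z^0)\ne0$.

Let $z^0\notin\L$. We need a function $\ell\in\B_1$ that vanishes at $z^0$ and is bounded away from zero on the union of the grids. If $z^0$ is not real, take $\ell(z)=e(\xi\cdot z)-e(\xi\cdot z^0)$, where $\xi$ is a real unit vector with $\xi\cdot\Im z^0\ne0$. If $z^0$ is real, rotate the axes so that its first coordinate differs from those of all points of $\L$. Then the union of the grids is a locally finite set that does not contain $z^0$, and we take $\ell(z)=1-\kappa(z-z^0)$. In both cases $1/\ell$ is bounded on $\bigcup_jU_j(r)$ for small $r$. Let $F^*$ be given by Proposition \ref{P5} with $g_j=1/\ell$. Then $F=1-\ell F^*$ is admissible and $F_0(z^0)=1$. By \eqref{ze} with the identity operator $\partial$, some $f\in X$ does not vanish at $z^0$.

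Now let $\l\in\L$. Rotate the axes so that the first coordinate of $\l$ differs from those of all other points of $\L$. Let $F$ be given by Proposition \ref{P5} with $g_j(z;p)=P_{j1}(z_1;p)$. It is admissible, and
\begin{equation}\label{or}
F_0(z)=C(z_1-\l_1)^{c_\l}+O(|z-\l|^{c_\l+1}),\qquad C\ne0.
\end{equation}
By \eqref{ze}, some $f\in X$ has a zero of order exactly $c_\l$ at $\l$.

A Banach space is not a countable union of proper closed subspaces. So for every countable set $Z\subset\C^d\setminus\L$ there is $f\in X$ that has no zeros in $Z$ and has order exactly $c_\l$ at every $\l\in\L$. We choose $f_0,\dots,f_d$ successively in this way. At the step $k$ we consider the irreducible components of $\{f_0=\dots=f_{k-1}=0\}$ that are not contained in $\L$ (for $k=0$ this is $\C^d$). We put into $Z$ one point outside $\L$ from each of them. After this step all the components not contained in $\L$ have dimension at most $d-k-1$. After the step $k=d$ none remain. \bs

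\bigskip

\section{Uniformly discrete sets}\label{S6}
\bigskip

\begin{Th}\label{T4}
For a nonempty uniformly discrete set $\L\subset\R^d$ the following conditions are equivalent:

{\rm(i)} the Fourier transform of $\sum_{\l\in\L}\d_\l$ is a pure point measure;

{\rm(ii)} there are $f\in\F$ and $c,C>0$ such that
$$
c\dist(x,\L)^2\le f(x)\le C\dist(x,\L)^2,\qquad x\in\R^d;
$$

{\rm(iii)} $\L$ has the form \eqref{ml}, where the coordinates of all $\phi_j$ are real series from $\F$.
\end{Th}
{\bf Remark}. For one modulated lattice on the line, the implication from (iii) to (i) is due to Y.~Meyer (\cite{M}, Th.~5.16).
\medskip

{\bf Proof}. Suppose (i). By Proposition \ref{P4}, $\L$ is almost periodic. Passing to the limit in \eqref{po}, we see that every set $\L_\tau$, $\tau\in G$, satisfies \eqref{b} with the coefficients $b_\g e(\g\cdot\tau)$. The same $m$ serves for all these sets. The mapping $f\mapsto f(\tau+\cdot)$ takes the space $X$ from the proof of Theorem \ref{T3} bijectively onto the corresponding space for $\L_\tau$. Hence, if $0\notin\L_\tau$, then $f(\tau)\ne0$ for some $f\in X$.

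If $0\in\L_\tau$ and $\xi$ is a real unit vector, then $\xi\cdot\nabla f(\tau)\ne0$ for some $f\in X$. This follows from \eqref{ze} and \eqref{or}, because the first axis can be taken not orthogonal to $\xi$. Such pairs $(\tau,\xi)$ form a compact set. So there are finitely many $f_i\in X$ such that $\sum_i|\xi\cdot\nabla f_i(\l)|^2$ is bounded away from zero for all $\l\in\L$ and all $\xi$. The second derivatives of $f_i$ are bounded. Therefore $\sum_i|f_i(x)|^2\ge c\dist(x,\L)^2$ whenever $\dist(x,\L)\le r$, with some $r,c>0$.

The set $\{\tau:\,\dist(0,\L_\tau)\ge r\}$ is compact too. Adding finitely many functions from $X$, we make $\sum_i|f_i|^2$ bounded away from zero on it. The function $\dist(x,\L)$ is bounded, and all $f_i$ are Lipschitz and vanish on $\L$. So $f=\sum_i|f_i|^2\in\F$ satisfies (ii).

Suppose (ii), with $f\in\F_\s$. If $\|f(\cdot+t)-f\|_\infty<c\e^2$, then each of the sets $\L$, $\L-t$ lies in the $\e$-neighborhood of the other. For small $\e$ this means that
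$$
\L-t=\{\l+x_\l(t)\}_{\l\in\L},\qquad|x_\l(t)|<\e.
$$
Thus $\L$ is almost periodic, and it has the form \eqref{ml} by Theorem \ref{T1}.

At the points of $\L$ the gradient of $f$ vanishes and the Hessian is at least $2cI$. Consider the holomorphic mapping
$$
(F,x)\mapsto\big(\nabla F(\l+x_\l)\big)_{\l\in\L}
$$
from $\B_\s\times\ell^\infty(\L,\C^d)$ to $\ell^\infty(\L,\C^d)$. By the implicit function theorem, its zeros near $(f,0)$ are given by $x=H(F)$ with a holomorphic $H$. The points of $\L-t$ are critical for $f(\cdot+t)$. So $(x_\l(t))_\l=H(f(\cdot+t))$ on a Bohr neighborhood. The function $t\mapsto f(\cdot+t)$ belongs to $W(\B_\s)$. By Proposition \ref{P1}, all the functions $x_\l(t)$ coincide with series from $W(\C^d)$ on one Bohr neighborhood.

Let $\phi=\phi_j$ and $L=L_j$. For $t$ in a Bohr neighborhood $V\subset L$ and all $y\in L$, the point $y+\phi(y+t)$ of $\L-t$ is close to $\l=y+\phi(y)$. Hence
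$$
\phi(y+t)=\phi(y)+x_\l(t),\qquad t\in V.
$$
So, for small $V$, the mapping $\phi$ coincides with an absolutely convergent series on every translate of $V$. Take $\chi$ vanishing outside $V$, and $t_l$, $w$ as in \eqref{pu}, on the lattice $L$. Then $\phi=w^{-1}\sum_l\chi(\cdot-t_l)\phi$ is an absolutely convergent series on $L$. Reducing its frequencies modulo the dual lattice $L^*$ and taking the real part, we get (iii).

Suppose (iii). It suffices to consider one modulated lattice. For $\p\in S_0$
$$
\sum_{y\in L}\p(y+\phi(y))=\sum_\a\frac1{\a!}\sum_{y\in L}\phi(y)^\a\,\partial^\a\p(y),
$$
and the double series converges absolutely by Cauchy's inequalities. Let $\nu_\a$ be the Fourier transform of $\sum_{y\in L}\phi(y)^\a\d_y$. By Poisson's formula it is a pure point measure, and $|\nu_\a|(B(r))\le C(r)\|\phi\|_W^{|\a|}$. So the Fourier transform of our measure is $\sum_\a(-2\pi i\xi)^\a\nu_\a/\a!$, and this series converges in variation on every ball. This gives (i). \bs
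\medskip

The last result is a crystallographic restriction. The topological obstruction used in its proof is known in physics for continuous atomic surfaces in a finite-dimensional torus (\cite{FHS}, \cite{Lv}).

\begin{Cor}\label{C1}
Let $\L\subset\R^2$ be a nonempty uniformly discrete set that satisfies \eqref{b}. Let $O$ be a rotation such that $O\L$ is a translate of $\L$, or a limit of translates with respect to $D$. Then the order of $O$ is $1$, $2$, $3$, $4$ or $6$.
\end{Cor}
{\bf Remark}. Uniform discreteness cannot be omitted, as the union of five rotated square lattices shows.
\medskip

{\bf Proof}. We have $O\L=\L_{\tau_0}$ for some $\tau_0\in G$. Hence $|b_{O\g}|=|b_\g|$ for all $\g$. Some $b_\g$ with $\g\ne0$ does not vanish, so \eqref{b} shows that $O$ has a finite order $n$.

Write $\L$ as in Theorem \ref{T4}(iii). For all $\tau\in G$
$$
\L_\tau=\bigcup_j\{y+\phi_j(\tau+y):\ y\in\R^2,\ e(\xi\cdot(\tau+y))=1\text{ for all }\xi\in L_j^*\}.
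$$
Indeed, this is true for $\tau\in\R^2$, and both sides are continuous in $\tau$. All the points listed here are different, because $\L_\tau$ is uniformly discrete.

Let $V_j$ be the rational span of $L_j^*$; it is a plane over $\Q$. Every $\Q$-linear function $\theta:\R^2\to\R$ defines an element $\tau_\theta\in G$ by $e(\g\cdot\tau_\theta)=e(\theta(\g))$. Define $v_j(\theta)\in\R^2$ by
$$
v_j(\theta)\cdot\xi=-\theta(\xi),\qquad\xi\in V_j.
$$
The linear mapping $v_j$ determines $V_j$, namely as the set of those $\xi$ for which this equality holds with every $\theta$. By the formula for $\L_\tau$, the points of $\L_{\tau_0+\tau_\theta}$ have the form $y+v_j(\theta)+O(1)$ with $y$ independent of $\theta$. They depend continuously on $\theta$ in every finite-dimensional space of such functions.

Suppose that $V_i\cap V_j=\{0\}$. Then we can choose $\theta$, depending linearly on $w\in\R^2$, so that $v_i(\theta)=0$ and $v_j(\theta)=w$. The difference between a point of the $j$-th part and a point of the $i$-th part equals $w$ plus a bounded continuous function of $w$. By Brouwer's theorem it vanishes for some $w$, which is impossible. So any two planes $V_j$ have a nonzero intersection. Consequently, either all of them contain one line, or they lie in a three-dimensional space over $\Q$.

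When $s\in\R$ varies, the points of $\L_{\tau_0+\tau_{s\theta}}$ never meet. So their trajectories, and the set $\{v_j(\theta)\}_j$ of their mean velocities, depend only on $\theta$ and the set $\L_{\tau_0}=O\L$. We can also compute these velocities from the representation of $O\L$ with the lattices $OL_j$. A real vector space is not a finite union of proper subspaces, so both representations give the same collection of linear mappings $v_j$. Therefore $O$ permutes the planes $V_j$.

Thus the intersection or the sum of these planes is an $O$-invariant space of dimension $1$, $2$ or $3$ over $\Q$. Identifying $\R^2$ with $\C$, we see that it is a vector space over $\Q(e^{2\pi i/n})$. So the degree of this field is at most $3$, and $n\in\{1,2,3,4,6\}$. \bs

\bigskip

\end{document}
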